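\documentclass[12pt,reqno,a4paper]{article}
\usepackage{geometry,amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\X}{\mathbb X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\1}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\mathrm d}
\setlist[enumerate]{label={\normalfont(\alph*)}}

\title{\bf\Large Orthogonal polynomial duality of moving Poisson particles
and exceptional times for continuum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

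\begin{document}
\maketitle

\begin{abstract}
We study the Poisson Boolean model and Voronoi percolation when the particles
perform independent Brownian motions or, more generally, isotropic L\'evy
processes. Using orthogonal polynomial duality with reservoirs, we prove in every
dimension $d\ge2$ that Brownian motion run for a time $t\le1$ decorrelates
connection events at least as much as exchanging a fraction of order $\sqrt t$ of
the particles with a reservoir. We deduce that, under Brownian motion, both
critical planar models are noise sensitive and have exceptional times with an
unbounded cluster. For Voronoi percolation we find the exact time scale of
decorrelation, and we obtain exceptional times for every non-trivial isotropic
L\'evy motion.
\end{abstract}

{\small\noindent\textbf{Keywords ---} Dynamical percolation; Boolean model;
Voronoi percolation; Brownian particles; orthogonal polynomial duality; noise
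sensitivity; exceptional times.}

\section{Introduction}

Critical planar percolation has no infinite cluster, but it reacts strongly to
small perturbations. When the sites are resampled independently, as in the
dynamical percolation of \cite{HPS}, crossings of large squares decorrelate in a
vanishing time \cite{BKS}, and an infinite cluster appears at a random set of
exceptional times \cite{SS,GPS}. The analysis rests on the fact that resampling
is diagonal in a basis of orthogonal polynomials and damps those of high degree.

In continuum percolation a natural dynamics is to let the particles move. The
dynamic Boolean model was introduced by van den Berg, Meester and White
\cite{BMW}, who ruled out exceptional times away from criticality. For the
critical planar model, Ahlberg, Broman, Griffiths and Morris \cite{ABGM} raised
the problem of exceptional times under Brownian motion, and proposed noise
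sensitivity as a first step. Brownian perturbations of Voronoi percolation were
put forward in \cite{AB}. The difficulty is that motion conserves particles. It
does not damp a polynomial of high degree whose coefficients vary slowly in
space, so that information on the degree alone is not enough.

In this paper we solve the Brownian problem for both models. As in the discrete
setting of Floreani, Redig and Sau \cite{FRS}, the orthogonal polynomials
of a closed particle system remain duality functions when reservoirs are
attached, the reservoirs acting on the dual particles by absorption. Time
correlations of closed systems, of open systems and of all their mixtures are
then quadratic forms in the same coefficients. This allows us to turn the motion
off and the reservoirs on, continuously, and to ask at what rate one can be
traded for the other.

More precisely, we show that for connection events a displacement of size
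$\varepsilon$ is worth an exchange of a fraction of order $\varepsilon$ of the
particles. There are two geometric reasons. First, with high probability there is
a place near a given particle where it would have no effect on connectivity, and
moving it there is as good as removing it. Second, its effect is a step function
of its position. Hence only a bounded number of the $1/\varepsilon$ small moves
leading to that place matter. Atypical surroundings are discarded because their
probability is exponentially small in a volume, whereas overriding them costs
only the exponential of a surface.

\subsection{Main results, earlier work and plan of the paper}

Our first result, Theorem \ref{thm:main}, is the \emph{comparison between motion
and reservoirs} just described. It holds in all dimensions $d\ge2$ and at all
intensities, with constants independent of the size of the event.

Our second result, Theorem \ref{thm:exc}, is the existence of \emph{exceptional
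times under Brownian motion} in the critical planar Boolean and Voronoi models.
The closest earlier result is due to Vanneuville \cite{V}. He obtained
exceptional times for Voronoi percolation when the colours are resampled, and
when the particles follow L\'evy processes with sufficiently heavy tails, such as
stable processes of small index. That argument, like its lattice predecessors
\cite{BGS,GV}, uses long jumps to move the spectral sample away from its typical
positions. For Voronoi percolation we cover every non-trivial isotropic L\'evy
process, with or without jumps.

Our third result, Theorem \ref{thm:ns}, is \emph{noise sensitivity under motion}
for both models. For Brownian Voronoi percolation, crossings at scale $n$
decorrelate exactly on the time scale $(n^2\alpha_4(n))^{-2}$, where $\alpha_4$
is the four-arm probability. This is the square of the time scale found for
resampling dynamics in \cite{V,BPY}.

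Several tools are borrowed. The duality for independent particles in the
continuum goes back to Surgailis \cite{Su}; see also \cite{FJRW}. Trading two
parameters through an inequality between derivatives is the method of Aizenman
and Grimmett \cite{AG}, applied here to a correlation instead of a probability.
Differential inequalities in the noise parameter were developed in \cite{TV}. For
the reservoir dynamics we quote estimates from \cite{V,BPY} in the Voronoi case,
and we adapt the method of Schramm and Steif \cite{SS} in the Boolean case.

Section \ref{sec:setting} defines the models and Section \ref{sec:duality}
presents the duality. Section \ref{sec:comparison} proves the comparison theorem,
which is applied in Section \ref{sec:appl}. Appendix \ref{app} contains the
estimates for the Boolean model in contact with reservoirs.

\section{Setting}\label{sec:setting}

We first describe the static models and the events of interest, and then the two
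dynamics. Throughout, $d\ge2$, $\B(x,r)$ is the closed Euclidean ball,
$\Lambda_r(z)=z+[-r,r]^d$ and $\Lambda_r=\Lambda_r(0)$. A \emph{box} is a product
of $d$ compact intervals, possibly reduced to points. Unless stated otherwise,
the constants $c,C>0$ depend only on $d$ and on the intensities.

\subsection{Percolation models}

A particle has a position in $\R^d$, a colour in $\mathbb S$ and a label in
$\{0,1\}$. Here $\mathbb S=\{+\}$ for the \emph{Boolean model} and
$\mathbb S=\{+,-\}$ for \emph{Voronoi percolation}. Labels have no effect on the
models and are only a device for the proofs. Given intensities
$\lambda_\sigma>0$, let $m$ be the measure on
$\X=\R^d\times\mathbb S\times\{0,1\}$ with Lebesgue density $\lambda_\sigma/2$
for colour $\sigma$ and either label. Let $\eta$ be a Poisson process of
intensity $m$. In geometric statements we identify a particle with its position.

Write $r(y)=\min_{p\in\eta}|y-p|$. The \emph{tile} of $p\in\eta$ is the closed
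convex set
\[
V_p=\begin{cases}\B(p,1)&\text{in the Boolean model},\\
\{y:|y-p|=r(y)\}&\text{in Voronoi percolation}.\end{cases}
\]
The \emph{occupied set} $\cO(\eta)$ is the union of the tiles of the $+$
particles, and its complement is called \emph{vacant}. Adding a $+$ particle can
only increase $\cO$, and adding a $-$ particle can only decrease it.

\begin{definition}[\textsc{connection functions}]
Let $Q$ be a box with non-empty interior, $A\subset Q$ a box, and $A'$ a
non-empty union of faces of $Q$ with $\operatorname{dist}(A,A')>2$. The
associated \emph{connection function} $f(\eta)$ is the indicator that a path in
$\cO(\eta)\cap Q$ joins $A$ to $A'$.
\end{definition}

Set $D_xf(\eta)=f(\eta+\delta_x)-f(\eta)$. The \emph{total influence} of $f$ is
\[
\cI(f)=\int\E[(D_xf)^2]\,m(\dd x).
\]
It is finite for connection functions. Indeed, $D_xf\ne0$ requires the tile of
$x$ to meet $Q$, which has probability at most $e^{-c|x|^d}$ for large $|x|$.

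\subsection{Particle dynamics}

Let $(Z_t)_{t\ge0}$ be a L\'evy process in $\R^d$ which is \emph{isotropic},
i.e.\ whose law is invariant under orthogonal maps. In the \emph{moving system}
$(\eta_t)_{t\ge0}$, each particle of $\eta_0=\eta$ is displaced by an independent
copy of $Z$ and keeps its colour and label. This process is stationary. We put
\[
\kappa(t)=\E[1\wedge|Z_t|].
\]
For Brownian motion $\kappa(t)\asymp\sqrt t$ on $[0,1]$. If $Z$ is not
identically zero, then $\kappa$ is continuous, subadditive and positive on
$(0,\infty)$. Comparing $t$ with $\lceil1/t\rceil t$ gives
\begin{equation}\label{eq:kappa}
\kappa(t)\ge\tfrac t2\min_{[1,2]}\kappa,\qquad 0<t\le1.
\end{equation}

In the \emph{reservoir dynamics} $(\eta^{\rm res}_s)_{s\ge0}$, also started from
$\eta$, particles do not move. Each is removed at rate one, and new ones are
created with intensity $m(\dd x)\,\dd s$. We write
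\[
\Phi_f(s)=\E\big[f(\eta^{\rm res}_0)f(\eta^{\rm res}_s)\big].
\]

\section{Orthogonal dualities}\label{sec:duality}

In this section we express time correlations through dual particles. We then
study the resulting norms when the dual particles are confined to small cells.

\subsection{Duality with reservoirs}

The coefficients of a square-integrable function $\phi(\eta)$ in the Charlier
(Wiener--It\^o) expansion are
\begin{equation}\label{eq:binomial}
\phi_n(x_1,\dots,x_n)=\E[D_{x_1}\cdots D_{x_n}\phi]
=\sum_{S\subset\{1,\dots,n\}}(-1)^{n-|S|}\,
\E\,\phi\Big(\eta+\sum_{k\in S}\delta_{x_k}\Big).
\end{equation}
They satisfy
$\E[\phi\chi]=\sum_{n\ge0}\frac1{n!}\langle\phi_n,\chi_n\rangle$, with scalar
products in $L^2(m^{\otimes n})$; see \cite[Chapter 18]{LP}. Note that
$(D_x\phi)_n=\phi_{n+1}(x,\cdot)$ for bounded $\phi$.

Let $P$ be a sub-Markov kernel on $\X$ which is symmetric with respect to $m$.
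Construct $\eta'$ from $\eta$ as follows. Independently, each particle $x$ moves
according to $P(x,\cdot)$ or, with the remaining probability, is removed. Then an
independent Poisson process of intensity $(1-P1)m$ is added. The result $\eta'$
has the law of $\eta$. Put $\Gamma(P)\phi(\eta)=\E[\phi(\eta')\mid\eta]$.

\begin{proposition}[\textsc{orthogonal duality}, cf.\ \cite{Su,FRS}]
\label{prop:duality}
For all $n$, we have $(\Gamma(P)\phi)_n=P^{\otimes n}\phi_n$.
\end{proposition}

\begin{proof}
For $u\in L^1(m)\cap L^\infty(m)$, let
$e_u=e^{-\int u\,\dd m}\prod_{x\in\eta}(1+u(x))$. Then $(e_u)_n=u^{\otimes n}$,
and these functions span a dense subspace of $L^2$. By independence and symmetry,
\[
\Gamma(P)e_u=e^{-\int u\,\dd m}\,e^{\int u(1-P1)\,\dd m}
\prod_{x\in\eta}(1+Pu(x))=e_{Pu}.
\]
The claim follows since $\Gamma(P)$ and $P^{\otimes n}$ are contractions.
\end{proof}

\begin{remark}[\textsc{comparison with \cite{FRS}}]
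By the Mecke formula, the expectations on the right of \eqref{eq:binomial} pair
$\phi$ with factorial measures, which are the classical duality functions. Thus
\eqref{eq:binomial} is the continuum form of the binomial expansion obtained in
\cite{FRS} by exponentiating the annihilation operator. There, a dual particle
absorbed by a reservoir of parameter $\theta_L$ has weight $\theta_L-\theta$,
where $\theta$ is the parameter of the polynomials. For our reservoirs this
weight is zero, which is why $P$ simply loses mass.
\end{remark}

Inequalities between operators are understood in the sense of quadratic forms.
For $P\ge0$ we define the Hilbert seminorm
\[
\|\phi\|_P^2=\E[\phi\,\Gamma(P)\phi]
=\sum_{n\ge0}\frac1{n!}\langle\phi_n,P^{\otimes n}\phi_n\rangle .
\]
Tensor products preserve the order of non-negative operators, so that
\begin{equation}\label{eq:mono}
0\le P\le P'\quad\Longrightarrow\quad
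\E[\phi]^2\le\|\phi\|_P^2\le\|\phi\|_{P'}^2 .
\end{equation}
Let $p_t$ be the transition kernel of one moving particle. Then
$p_t=p_{t/2}^2\ge0$ and
\[
\E[f(\eta_0)f(\eta_t)]=\|f\|_{p_t}^2,\qquad \Phi_f(s)=\|f\|_{e^{-s}\Id}^2 .
\]
In particular, $\Phi_f$ is non-increasing.

For a bounded $f$ with $\cI(f)<\infty$ and a bounded self-adjoint operator $H$,
set
\[
\cI_P(f;H)=\sum_{n\ge1}\frac1{(n-1)!}
\langle f_n,(H\otimes P^{\otimes(n-1)})f_n\rangle .
\]
We use this for $H=\Id$ and for operators
$Ju(x)=\int(u(x)-u(y))\,j(x,\dd y)$ with a bounded symmetric jump kernel $j$. In
these cases,
\begin{align}
\cI_P(f):=\cI_P(f;\Id)&=\int\|D_xf\|_P^2\,m(\dd x)\le\cI(f),\label{eq:I}\\
\cI_P(f;J)&=\frac12\iint\|D_xf-D_yf\|_P^2\,j(x,\dd y)\,m(\dd x).\label{eq:IJ}
\end{align}
If $P_u=(1-u)P_0+uP_1$ with $P_0,P_1\ge0$, the symmetry of $f_n$ gives
\begin{equation}\label{eq:derivative}
\frac{\dd}{\dd u}\|f\|_{P_u}^2=\cI_{P_u}(f;P_1-P_0).
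\end{equation}
Termwise differentiation is justified by
$\sum_{n\ge1}\langle f_n,f_n\rangle/(n-1)!=\cI(f)<\infty$.

\subsection{Cellular kernels}

Consider two grids of cubes of diameter one, hence of side $d^{-1/2}$. Grid $1$
is grid $0$ shifted by half a side in every coordinate. A \emph{cell} is a set
$q\times\{\sigma\}\times\{k\}\subset\X$, where $q$ is a cube of grid $k$. Up to a
null set, the cells partition $\X$.

For a finite union of cells $W$, let $\mathsf E_W$ denote integration over the
restriction $\eta_W$. For a configuration $\zeta$ in $W$, let $|\zeta|$ be its
number of particles and put $\phi^\zeta(\eta)=\phi(\zeta+\eta_{W^c})$.

\begin{definition}[\textsc{cellular kernels}]
A symmetric sub-Markov kernel $P$ is \emph{cellular} if $P\ge\frac12\Id$ and $P$
never moves a particle out of its cell.
\end{definition}

\begin{lemma}[\textsc{localization}]\label{lem:norm}
Let $P$ be cellular, $W$ a finite union of cells, and $\phi,\chi$ bounded.
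\begin{enumerate}
\item If $|\phi|\le\chi$, then $\|\phi\|_P\le\|\chi\|_P$.
\item $\|\mathsf E_W\phi\|_P\le\|\phi\|_P$ and
$\|\phi-\mathsf E_W\phi\|_P^2\le\int_W\|D_x\phi\|_P^2\,m(\dd x)$.
\item If $\zeta$ has the law of $\eta_W$ and $K\ge0$ is an integer, then
\[
\frac{e^{-8(1+m(W))}}{K!}\,\E\big[\1_{\{|\zeta|\le K\}}\|\phi^\zeta\|_P^2\big]
\le\|\phi\|_P^2\le\E\big[\|\phi^\zeta\|_P^2\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) holds because $\|\phi\|_P^2=\E[\phi(\eta)\phi(\eta')]$.

For (b), note that $\mathsf E_W$ multiplies $\phi_n$ by $\prod_k\1_{W^c}(x_k)$.
Multiplication by each $\1_W(x_k)$ commutes with $P^{\otimes n}$, which gives the
first bound. The second follows from
$1-\prod_k\1_{W^c}(x_k)\le\sum_k\1_W(x_k)$ and $\1_WP\le\1_W$.

For (c), the regions $W$ and $W^c$ evolve independently, so that
$\Gamma(P)=\Gamma_W(P)\otimes\Gamma_{W^c}(P)$. Both factors are non-negative, and
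$\Gamma_W(\frac12\Id)\le\Gamma_W(P)\le\Id$. This gives the upper bound. For the
lower bound it suffices to prove, for functions $\phi$ of $\eta_W$ alone, that
\begin{equation}\label{eq:inverse}
\E[\chi^2]\le K!\,e^{8(1+m(W))}\,\|\phi\|_{\Id/2}^2,\qquad
\text{where }\chi=\1_{\{|\eta_W|\le K\}}\phi .
\end{equation}
Let $N=|\eta_W|$. By Jensen's inequality and the Mecke formula,
\[
\int_{W^k}\big(\E\chi(\eta+\delta_{x_1}+\dots+\delta_{x_k})\big)^2\,
\dd m^{\otimes k}
\le\E[N(N-1)\cdots(N-k+1)\chi^2]\le K!\,\E[\chi^2].
\]
The expansion \eqref{eq:binomial} has $2^n$ terms, and therefore
$\langle\chi_n,\chi_n\rangle\le4^n(1+m(W))^nK!\,\E[\chi^2]$. By Cauchy--Schwarz,
\[
\E[\chi^2]^2=\E[\chi\phi]^2
\le\|\phi\|_{\Id/2}^2\sum_n\frac{2^n}{n!}\langle\chi_n,\chi_n\rangle
\le\|\phi\|_{\Id/2}^2\,K!\,e^{8(1+m(W))}\,\E[\chi^2],
\]
which is \eqref{eq:inverse}.
\end{proof}

\section{Comparison of time correlations}\label{sec:comparison}

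The results on critical percolation will be derived from the following general
statement.

\begin{theorem}[\textsc{motion versus reservoirs}]\label{thm:main}
For either model there are $c,C>0$, depending only on $d\ge2$ and the
intensities, such that for every connection function $f$, every isotropic L\'evy
process and all $t\ge0$,
\begin{gather}
\E[f]^2\le\E[f(\eta_0)f(\eta_t)]\le\Phi_f\big(c\,\kappa(t)\big),
\label{eq:main}\\
\P\big(f(\eta_0)\ne f(\eta_t)\big)\le C\,\kappa(t)\,\cI(f).\label{eq:stable}
\end{gather}
\end{theorem}

Since $\cI(f)=-\Phi_f'(0)$, the second bound shows that the order $\kappa(t)$ in
the first one is optimal as $t\to0$. We prepare the proof with two groups of
geometric lemmas. Fix a connection function $f$, and let $\mathcal H$ be the
family of at most $4d$ axis-parallel hyperplanes which define the boxes $Q$ and
$A$.

\subsection{Pivotal blocks}

For $z\in\Z^d$ and an integer $\ell\ge1$, the \emph{block} $W=W_{\ell,z}$ is the
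union of the cells whose closed cube meets $\Lambda_{4\ell}(z)$. Let
\[
\pi_{\ell,z}=\1_{\{0<\mathsf E_Wf<1\}}
\]
be the indicator that the block is pivotal. It depends only on $\eta_{W^c}$. By
the Mecke formula, adding an $m$-uniform particle of $W$ to $\eta_W$ produces a
law which is absolutely continuous with respect to that of $\eta_W$. Hence
\begin{equation}\label{eq:Dpi}
|D_xf|\le\pi_{\ell,z}\qquad\text{a.s., for almost every }x\in W.
\end{equation}

\begin{lemma}[\textsc{surface cost}]\label{lem:surface}
For every cellular $P$ and every $\ell\ge1$,
\[
\sum_{z\in\Z^d}\|\pi_{\ell,z}\|_P^2\le e^{C\ell^{d-1}}\,\cI_P(f).
\]
\end{lemma}

\begin{proof}
Fix $z$ and put $\Lambda=\Lambda_{4\ell+3}(z)$. All positions in $W$ are at
distance at least $2$ from $\Lambda^c$. Define
\[
\Sigma=\partial\Lambda\cup\bigcup_{H\in\mathcal H}(H\cap\Lambda).
\]
The set $\Sigma\cap Q$ consists of the boundary of the box $Q\cap\Lambda$ and of
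hyperplane sections of this box. As $d\ge2$, it is path-connected or empty. It
contains $A'\cap\Lambda$, and it contains the corners of $A\cap\Lambda$ when this
box is not empty.

Let $\mathcal C$ be the set of cells within distance $2$ of $\Sigma$, so that
$|\mathcal C|\le C\ell^{d-1}$. Obtain $\eta^+$ from $\eta$ by emptying the $-$
cells of $\mathcal C$ and adding a uniform particle to each empty $+$ cell of
$\mathcal C$. Define $\eta^-$ in the same way, with the colours exchanged.

\smallskip\noindent\emph{Step 1: the surface overrides the block.}
Let $\tilde\eta$ agree with $\eta$ outside $W$. We claim that
\begin{equation}\label{eq:sandwich}
f(\eta^-)\le f(\tilde\eta)\le f(\eta^+).
\end{equation}
Since cells have diameter one, $\Sigma$ is occupied in $\eta^+$ and vacant in
$\eta^-$. Moreover,
\begin{equation}\label{eq:outside}
\cO(\eta^-)\setminus\Lambda\ \subset\ \cO(\tilde\eta)\setminus\Lambda\
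\subset\ \cO(\eta^+).
\end{equation}
In the Boolean model this holds because balls centred in $W$ stay in $\Lambda$.
For Voronoi percolation, let $y\notin\Lambda$ and let $q$ be any position in $W$.
The segment $[y,q]$ meets $\partial\Lambda$ at a point $w$ with $|w-q|\ge2$, and
$\eta^+$ has a $+$ particle within distance $1$ of $w$. So some $+$ particle of
$\eta^+$ is strictly closer to $y$ than $q$ is. Outside $W$, the configuration
$\eta^+$ has all the $+$ particles of $\tilde\eta$ and no additional $-$
particles. These two facts give the second inclusion. With the colours exchanged,
they show that if $y$ is vacant in $\tilde\eta$ then it is vacant in $\eta^-$,
which is the first inclusion.

Suppose that a path realizes $f(\tilde\eta)=1$. If it visits $\Lambda$, replace
the part between its first and last visit by a path in $\Sigma\cap Q$, starting
from a corner of $A\cap\Lambda$ if the original path starts in $\Lambda$. By
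\eqref{eq:outside}, $f(\eta^+)=1$. Next, a path realizing $f(\eta^-)=1$ avoids
both $\partial\Lambda$ and $A'\cap\Lambda$. It therefore stays outside $\Lambda$,
and $f(\tilde\eta)=1$. This proves \eqref{eq:sandwich}.

\smallskip\noindent\emph{Step 2: changing one cell at a time.}
For a cell $i$, let $\mathsf R_i$ be the Markov operator which empties $i$. Let
$\mathsf S_i$ be the one which adds a uniform particle to $i$ if it is empty, and
does nothing otherwise. For $\phi\ge0$,
\[
\mathsf R_i\phi\le e^{m(i)}\mathsf E_i\phi,\qquad
\mathsf S_i\phi\le\phi+m(i)^{-1}e^{m(i)}\mathsf E_i\phi .
\]
By Lemma \ref{lem:norm}(a,b), either operator increases the seminorm
$\|\cdot\|_P$ of a non-negative function by at most a constant factor.

Let $(\mathsf U_i^+,\mathsf U_i^-)$ equal $(\mathsf S_i,\mathsf R_i)$ for a $+$
cell and $(\mathsf R_i,\mathsf S_i)$ for a $-$ cell. By monotonicity,
$f-\mathsf R_if$ has the sign of the colour of $i$. Thus
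$(\mathsf U_i^+-\mathsf U_i^-)f=\mathsf S_i|f-\mathsf R_if|$. Ordering
$\mathcal C$ and using \eqref{eq:sandwich}, we get
\[
\pi_{\ell,z}\le\prod_{i\in\mathcal C}\mathsf U_i^+f
-\prod_{i\in\mathcal C}\mathsf U_i^-f
=\sum_{i\in\mathcal C}\Big(\prod_{j<i}\mathsf U_j^+\prod_{j>i}\mathsf U_j^-\Big)
\mathsf S_i|f-\mathsf R_if| .
\]
Since $f-\mathsf R_if$ has constant sign, it follows that
\begin{equation}\label{eq:pi}
\|\pi_{\ell,z}\|_P\le C^{|\mathcal C|}\sum_{i\in\mathcal C}\|f-\mathsf R_if\|_P.
\end{equation}

Put $g=f-\mathsf E_if$, so that $f-\mathsf R_if=g-\mathsf R_ig$. Lemma
\ref{lem:norm}(c), for the single cell $i$ and $K=0$, gives
$\|\mathsf R_ig\|_P\le C\|g\|_P$. By item (b) of the same lemma,
\[
\|f-\mathsf R_if\|_P^2\le C\int_i\|D_xf\|_P^2\,m(\dd x).
\]
Now square \eqref{eq:pi}, apply Cauchy--Schwarz and sum over $z$. Each cell
belongs to $\mathcal C$ for at most $C\ell^d$ values of $z$, and polynomial
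factors are absorbed in $e^{C\ell^{d-1}}$.
\end{proof}

\subsection{Dependence on the position of one particle}

For Voronoi percolation, let $\mathcal D_{\ell,z}$ be the event that
$r(y)\le\ell/2$ for all $y\in\Lambda_{3\ell}(z)$. For the Boolean model, let it
be the sure event. It depends only on the particles in $W_{\ell,z}$. Covering
$\Lambda_{3\ell}(z)$ by a bounded number of cubes of diameter $\ell/2$ shows that
\begin{equation}\label{eq:dense}
\P(\mathcal D_{\ell,z}^c)\le Ce^{-c\ell^d}.
\end{equation}

\begin{lemma}[\textsc{step structure}]\label{lem:step}
Let $\zeta\in\mathcal D_{\ell,z}$ be a configuration in $W_{\ell,z}$. There is a
family of at most $C(1+|\zeta|)^{2d}$ convex sets, not depending on the
configuration outside the block, with the following property. If
$x,x'\in\Lambda_{2\ell}(z)$ have the same colour, are not positions of particles
of $\zeta$, and belong to the same members of the family, then
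$(D_xf)^\zeta=(D_{x'}f)^\zeta$.
\end{lemma}

\begin{proof}
Let $\eta$ coincide with $\zeta$ in the block. Write $V_p$ for its tiles and
$V_p'$ for those of $\eta+\delta_x$. Let $F$ range over $Q$, $A$ and the faces
forming $A'$. By convexity, $f(\eta+\delta_x)$ is determined by the colours and
by which of the sets $V_p'\cap V_q'\cap F$ are non-empty, where $p=q$ is allowed.

In the Boolean model, only the sets involving the tile of $x$ depend on $x$. They
are non-empty exactly when $x$ lies in the closed $1$-neighbourhood of $F$ or of
$V_p\cap F$. These neighbourhoods are convex, and only particles $p\in\zeta$ can
contribute.

For Voronoi percolation, the function $h_p(y)=|y-x|^2-|y-p|^2$ is affine. For
$p,q\in\eta$ we have
\begin{gather*}
V_p'\cap V_q'\cap F=V_p\cap V_q\cap F\cap\{h_p\ge0\},\qquad
V_p'\cap V_x'\cap F=V_p\cap F\cap\{h_p=0\},\\
V_x'\cap F=\bigcup_{p\in\eta}\big(V_p\cap F\cap\{h_p\le0\}\big).
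\end{gather*}
Whether these sets are empty is decided by the signs of $h_p$ at the vertices $y$
of the polytopes $V_p\cap V_q\cap F$, that is, by the signs of $|y-x|-r(y)$.

The convex set $V_x'=\{y:|y-x|\le r(y)\}$ contains $x$ and, on
$\mathcal D_{\ell,z}$, no point with $\ell/2<|y-x|\le\ell$. It is therefore
contained in $\Lambda_{3\ell}(z)$, and all vertices outside $\Lambda_{3\ell}(z)$
give a positive sign. For a vertex $y\in\Lambda_{3\ell}(z)$, all nearest
particles belong to $\zeta$. Such a vertex is the unique intersection point of
$d$ hyperplanes, each of which is in $\mathcal H$ or is the bisector of two
particles of $\zeta$. There are at most $(|\zeta|^2+4d)^d$ such intersection
points $y$ in $\Lambda_{3\ell}(z)$. The open and closed balls with these centres
and radii $r(y)$ form the required family.
\end{proof}

Call $w\in\Z^d$ a \emph{hole} if, among the cells within distance $6$ of $w$, all
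$+$ cells are empty and all $-$ cells are non-empty. This has probability at
least $c$, independently for points at mutual distance at least $15$. Hence
\begin{equation}\label{eq:hole}
\P(\text{there is no hole in }\Lambda_\ell(z))\le e^{-c\ell^d}.
\end{equation}

\begin{lemma}[\textsc{holes absorb}]\label{lem:hole}
If $w$ is a hole, then $D_xf=0$ for all $x\in\B(w,1)$.
\end{lemma}

\begin{proof}
The ball $\B(w,4)$ is vacant, and the tile of an added particle $x$ is contained
in $\B(x,1)$. For Voronoi percolation the latter follows from convexity, since
$r\le1$ on $\B(w,6)$. Thus $\cO$ is unchanged, or gains a separate component of
diameter at most $2$. Such a component cannot meet both $A$ and $A'$.
\end{proof}

The next lemma is a Poincar\'e inequality for step functions. For general
functions its left-hand side would carry the factor $\varepsilon^2$. The gain of
one power is the source of the scale $\sqrt t$.

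\begin{lemma}\label{lem:poincare}
Let $\ell\ge10$ and $0<\varepsilon\le1$. Let $\psi$ be a measurable map from
$\Lambda_{2\ell}(z)$ to a Hilbert space which, outside a null set, takes at most
$M$ values and vanishes on $\B(w,1)$ for some $w\in\Lambda_\ell(z)$. Then
\[
\varepsilon\int_{z+[0,1]^d}\|\psi(x)\|^2\,\dd x\le
C_\ell M\varepsilon^{-d}\sum_q\iint_{q\times q}\1_{\{|x-y|\le\varepsilon\}}
\|\psi(x)-\psi(y)\|^2\,\dd x\,\dd y,
\]
where $q$ runs over the cubes of both grids contained in $\Lambda_{2\ell}(z)$.
\end{lemma}

\begin{proof}
Put $v(q)=\iint_{q\times q}\|\psi(x)-\psi(y)\|^2\,\dd x\,\dd y$. The common
refinement of the two grids consists of cubes of half the side. Any two of these
small cubes $b,b'$ which share a face lie in a common cube $q$ of one of the
grids, and then
\[
\int_b\|\psi\|^2\le2\int_{b'}\|\psi\|^2+Cv(q).
\]
Iterating along a shortest chain to the small cube containing $w$, we find
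$\int_{z+[0,1]^d}\|\psi\|^2\le C_\ell\sum_qv(q)$.

For $x,y\in q$, let $n=\lceil1/\varepsilon\rceil$ and $x_k=x+\frac kn(y-x)$.
Erasing the loops of the sequence $\psi(x_0),\dots,\psi(x_n)$ leaves fewer than
$M$ of its increments, with the same sum. So, for almost every $(x,y)$,
\[
\|\psi(x)-\psi(y)\|^2\le M\sum_{k=0}^{n-1}\|\psi(x_k)-\psi(x_{k+1})\|^2 .
\]
The linear map $(x,y)\mapsto(x_k,x_{k+1})$ has determinant $n^{-d}$. It sends
$q\times q$ into the set of pairs of $q$ at distance at most $\varepsilon$. Thus
\[
v(q)\le Mn^{d+1}\iint_{q\times q}\1_{\{|x-y|\le\varepsilon\}}
\|\psi(x)-\psi(y)\|^2\,\dd x\,\dd y,
\]
and we conclude with $n\le2/\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first compare the two derivatives in \eqref{eq:derivative}. For
$0<\varepsilon\le1$, consider a particle which attempts at rate one a jump
uniformly distributed in $\B(0,\varepsilon)$, and performs it only if it stays in
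its cell. Let $-J_\varepsilon$ be its generator, and set $J_0=0$. The jump kernel
is symmetric with total rate at most one, so $0\le J_\varepsilon\le2\,\Id$.

\begin{proposition}\label{prop:key}
There is $c_1\in(0,1]$, depending only on $d$ and the intensities, such that for
every cellular $P$ and every $\varepsilon\in[0,1]$,
\[
\cI_P(f;J_\varepsilon)\ge c_1\,\varepsilon\,\cI_P(f).
\]
\end{proposition}

\begin{proof}
Let $\varepsilon>0$, and let $\ell\ge10$ and $K$ be integers chosen below. Write
$\zeta$ for the configuration in $W_{\ell,z}$. Let $G_z$ be the event that
$\mathcal D_{\ell,z}$ holds, that $\Lambda_\ell(z)$ contains a hole, and that
$|\zeta|\le K$. It depends only on $\zeta$. Let $\X_z$ be the set of $x\in\X$
with position in $z+[0,1)^d$.

By Lemma \ref{lem:norm}(a,c) and \eqref{eq:Dpi}, for almost every $x\in\X_z$,
\[
\|D_xf\|_P^2\le\E\big[\1_{G_z}\|(D_xf)^\zeta\|_P^2\big]
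+\P(G_z^c)\,\|\pi_{\ell,z}\|_P^2 .
\]
Integrate over $\X_z$ and sum over $z$. By Lemma \ref{lem:surface},
\eqref{eq:dense} and \eqref{eq:hole}, the last term contributes at most
\[
C\Big(e^{-c\ell^d}+\sup_z\P\big(|\eta_{W_{\ell,z}}|>K\big)\Big)
e^{C\ell^{d-1}}\,\cI_P(f).
\]
Choose first $\ell$ and then $K$ so that this is at most $\frac12\cI_P(f)$. The
choice does not depend on $f$, $P$ or $\varepsilon$. As $\cI_P(f)$ is finite,
\begin{equation}\label{eq:absorbed}
\cI_P(f)\le2\sum_z\E\Big[\1_{G_z}\int_{\X_z}\|(D_xf)^\zeta\|_P^2\,m(\dd x)\Big].
\end{equation}

Fix $\zeta\in G_z$ and a colour. The function $\psi(x)=(D_xf)^\zeta$ does not
depend on the label of $x$, so it is the same function of the position on the
cells of both grids. By Lemmas \ref{lem:step} and \ref{lem:hole}, it satisfies
the assumptions of Lemma \ref{lem:poincare} for the norm $\|\cdot\|_P$, with
$M=2^{C(1+K)^{2d}}$. Hence \eqref{eq:absorbed} yields
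\[
\varepsilon\,\cI_P(f)\le C\varepsilon^{-d}\sum_z\sum_i
\iint_{i\times i}\1_{\{|x-y|\le\varepsilon\}}\,
\E\big[\1_{G_z}\|(D_xf-D_yf)^\zeta\|_P^2\big]\,\dd x\,\dd y,
\]
where $i$ runs over the cells whose cube lies in $\Lambda_{2\ell}(z)$. By the
lower bound in Lemma \ref{lem:norm}(c), the expectation is at most
$C\|D_xf-D_yf\|_P^2$. Each cell is counted a bounded number of times. By
\eqref{eq:IJ}, the right-hand side is thus at most $C\,\cI_P(f;J_\varepsilon)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
The lower bound is contained in \eqref{eq:mono}. For the upper bound, we start by
dominating $p_t$ by a cellular kernel.

Let $\Theta$ be uniform on the unit sphere. The function
$\rho\mapsto1-\E\cos(\rho\Theta_1)$ is continuous and positive on $(0,\infty)$.
It is asymptotic to $\rho^2/(2d)$ at $0$ and, since $d\ge2$, tends to $1$ at
infinity. By isotropy, the Fourier multiplier of $\Id-p_t$ therefore satisfies
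\[
1-\E\cos(\xi\cdot Z_t)\ge c\,\E\big[1\wedge(|Z_t|^2|\xi|^2)\big].
\]
On the other hand, allowing jumps out of the cells increases the quadratic form
of $J_\varepsilon$. The resulting operator has a Fourier multiplier bounded by
$2(1\wedge\varepsilon^2|\xi|^2)$. Consequently there is $c_0\in(0,1]$, depending
only on $d$, such that
\[
0\le p_t\le P_1:=\Id-\frac{c_0}4\,\E\big[J_{1\wedge|Z_t|}\big].
\]

Let $\delta=c_0c_1\kappa(t)/4$ and $P_0=(1-\delta)\Id$. Both $P_0$ and $P_1$ are
cellular, and so is $P_u=(1-u)P_0+uP_1$ for $u\in[0,1]$. By
\eqref{eq:derivative} and Proposition \ref{prop:key},
\[
\frac{\dd}{\dd u}\|f\|_{P_u}^2=\delta\,\cI_{P_u}(f)
-\frac{c_0}4\,\E\big[\cI_{P_u}(f;J_{1\wedge|Z_t|})\big]\le0 .
\]
Together with \eqref{eq:mono} and $1-\delta\le e^{-\delta}$, this gives
\[
\|f\|_{p_t}^2\le\|f\|_{P_1}^2\le\|f\|_{P_0}^2\le\Phi_f(\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:stable}]
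Apply \eqref{eq:derivative} along the segment from $p_t$ to $\Id$, and bound
$P_u$ by $\Id$. By \eqref{eq:IJ}, with $Z_t$ independent of $\eta$,
\[
\P(f(\eta_0)\ne f(\eta_t))=2\big(\|f\|_\Id^2-\|f\|_{p_t}^2\big)
\le\int\E\big[(D_{x+Z_t}f-D_xf)^2\big]\,m(\dd x).
\]
It remains to show that, for $v\in\R^d$,
\begin{equation}\label{eq:shift}
\int\E\big[(D_{x+v}f-D_xf)^2\big]\,m(\dd x)\le C(1\wedge|v|)\,\cI(f).
\end{equation}
The left-hand side is at most $4\cI(f)$, so we may assume $|v|\le1$.

Let $L_z$ be the least $\ell\ge1$ for which $\mathcal D_{\ell,z}$ holds. Suppose
that $L_z=\ell$ and $x\in\X_z$. Up to null sets, $(D_{x+v}f-D_xf)^2$ is at most
$\pi_{\ell,z}$, and it vanishes unless one of the convex sets of Lemma
\ref{lem:step} contains exactly one of $x$ and $x+v$. For a given convex set,
such $x$ occupy a length at most $2|v|$ on each line parallel to $v$. They thus
form a subset of $\X_z$ of measure at most $C|v|$. The event $\{L_z=\ell\}$
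depends only on the block $W_{\ell,z}$, of which $\pi_{\ell,z}$ is independent.
So the left-hand side of \eqref{eq:shift} is at most
\[
C|v|\sum_{\ell\ge1}\sum_z
\E\big[\1_{\{L_z=\ell\}}(1+|\eta_{W_{\ell,z}}|)^{2d}\big]\,\E[\pi_{\ell,z}]
\le C|v|\sum_{\ell\ge1}\ell^{2d^2}e^{-c\ell^d}e^{C\ell^{d-1}}\,\cI(f).
\]
Here we used Cauchy--Schwarz, \eqref{eq:dense} at scale $\ell-1$, and Lemma
\ref{lem:surface} with $P=\Id$. The series converges, which proves
\eqref{eq:shift}.
\end{proof}

\section{Exceptional times and noise sensitivity}\label{sec:appl}

From now on $d=2$ and the models are critical. For the Boolean model, $\lambda_+$
is the critical intensity. For Voronoi percolation,
$\lambda_+=\lambda_-=\frac12$. In both cases $\cO(\eta)$ has a.s.\ no unbounded
component \cite{ATT,Ta}, so the set
\[
\mathcal E=\{t\in[0,1]:\cO(\eta_t)\text{ has an unbounded component}\}
\]
has a.s.\ Lebesgue measure zero. Constants may now depend on the law of $Z$.

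\begin{theorem}[\textsc{exceptional times}]\label{thm:exc}\leavevmode
\begin{enumerate}
\item In the critical Boolean model with Brownian particles, $\mathcal E$ is
a.s.\ non-empty and has positive Hausdorff dimension.
\item In critical Voronoi percolation, $\mathcal E$ is a.s.\ non-empty for every
isotropic L\'evy process which is not identically zero. For Brownian particles,
its Hausdorff dimension is a.s.\ at least $1/2$.
\end{enumerate}
\end{theorem}

Let $g_n$, $n\ge2$, be the indicator of an occupied left-right crossing of
$\Lambda_n$. For Voronoi percolation, let $\alpha_4(n)$ be the probability of
four arms of alternating colours from $\partial\Lambda_1$ to $\partial\Lambda_n$.

\begin{theorem}[\textsc{noise sensitivity}]\label{thm:ns}
Let $Z$ be an isotropic L\'evy process which is not identically zero.
\begin{enumerate}
\item In the critical Boolean model there is $\beta>0$ such that, for all $t>0$,
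\[
0\le\Cov\big(g_n(\eta_0),g_n(\eta_t)\big)\le C\,\kappa(t)^{-2}\,n^{-\beta}.
\]
\item In critical Voronoi percolation, as $n\to\infty$,
\begin{align*}
\Cov\big(g_n(\eta_0),g_n(\eta_{t_n})\big)&\to0
&&\text{if }\ \kappa(t_n)\,n^2\alpha_4(n)\to\infty,\\
\P\big(g_n(\eta_0)\ne g_n(\eta_{t_n})\big)&\to0
&&\text{if }\ \kappa(t_n)\,n^2\alpha_4(n)\to0.
\end{align*}
For Brownian particles the threshold is thus $t_n\asymp(n^2\alpha_4(n))^{-2}$.
\end{enumerate}
\end{theorem}

\subsection{Correlations under the reservoir dynamics}

For $R>0$, let $f_R$ be the indicator of an occupied path from $0$ to
$\partial\Lambda_R$, and let $\alpha(R)=\E[f_R]$. For $R\ge3$ this is a
connection function. The following proposition is proved in Appendix \ref{app}.

\begin{proposition}[\textsc{Boolean model}]\label{prop:boolean}
There is $\beta\in(0,\frac12)$ such that, for all $s\in(0,1]$, $n\ge2$ and
$R\ge3$,
\[
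\Phi_{g_n}(s)-\E[g_n]^2\le Cs^{-2}n^{-\beta},\qquad
\Phi_{f_R}(s)\le Cs^{-2+2\beta}\alpha(R)^2 .
\]
\end{proposition}

For Voronoi percolation we rely on known results. Let $\Phi^{\rm col}_f(s)$ be
the analogue of $\Phi_f(s)$ for the dynamics in which positions are frozen and
colours are resampled at rate one. Vanneuville \cite{V} proves that
\begin{gather}
\int_0^1\Phi^{\rm col}_{f_R}(s)\,\dd s\le C\alpha(R)^2\quad\text{for all }R\ge3,
\label{eq:V1}\\
\Phi^{\rm col}_{g_n}(s_n)-\E[g_n]^2\to0\quad\text{if }s_nn^2\alpha_4(n)\to\infty.
\label{eq:V2}
\end{gather}
The first statement is the second moment estimate behind his theorem on
exceptional times for this dynamics. By the Harris inequality, starting the arm
at $\Lambda_1$ instead of $0$ changes $\alpha(R)$ only by a bounded factor. We
also use the estimate on the expected size of the pivotal process from
\cite[Section 3.4]{BPY},
\begin{equation}\label{eq:V3}
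\cI(g_n)\le Cn^2\alpha_4(n).
\end{equation}

The one-particle kernel of the colour dynamics is $e^{-s}\Id+(1-e^{-s})\Pi$,
where $\Pi$ is the orthogonal projection which averages over the colour. By
\eqref{eq:mono}, $\Phi_f\le\Phi_f^{\rm col}$. Hence \eqref{eq:V1} and
\eqref{eq:V2} also hold with $\Phi$ in place of $\Phi^{\rm col}$.

\subsection{Proofs of Theorems \ref{thm:exc} and \ref{thm:ns}}

We may take $c\le1$ in \eqref{eq:main}.

\begin{proof}[Proof of Theorem \ref{thm:ns}]
Item (a) follows from \eqref{eq:main} and Proposition \ref{prop:boolean}. The
first half of (b) follows from \eqref{eq:main} and \eqref{eq:V2}, and the second
half from \eqref{eq:stable} and \eqref{eq:V3}.
\end{proof}

For exceptional times we use the second moment criterion of \cite{HPS,SS}, which
we verify for moving particles.

\begin{lemma}\label{lem:frostman}
Let $\gamma\in[0,1)$ and suppose that
\begin{equation}\label{eq:energy}
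\sup_{R\ge3}\ \alpha(R)^{-2}\int_0^1t^{-\gamma}\,
\E[f_R(\eta_0)f_R(\eta_t)]\,\dd t<\infty .
\end{equation}
Then a.s.\ $\mathcal E$ is non-empty and has Hausdorff dimension at least
$\gamma$.
\end{lemma}

\begin{proof}
Let $T_R=\{t\in[0,1]:f_R(\eta_t)=1\}$ and $T=\bigcap_R\overline{T_R}$. We first
check that $T\subset\mathcal E$ a.s.

Choose $M$ with $\P(\sup_{t\le1}|Z_t|\le M)\ge\frac12$. By the strong Markov
property, a particle which visits a given ball before time $1$ is within distance
$M$ of that ball at time $1$ with probability at least $\frac12$. So only
finitely many particles visit each ball during $[0,1]$. Also, the particles which
move by at most $M$ form a Poisson process of positive intensity, so Voronoi
tiles remain bounded. In both models, $\cO(\eta_t)\cap\Lambda_R$ is thus
determined for all $t\le1$ by finitely many particles.

Let $t_k\in T_R$ converge monotonically to $t$. Along a subsequence, the same
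chain of tiles realizes the connection. By compactness, the intersections in this
chain remain non-empty in the limit. Hence $f_R(\eta_t)=1$ or $f_R(\eta_{t-})=1$.
For $t\in T$, the origin is therefore in an unbounded component of $\cO(\eta_t)$
or of $\cO(\eta_{t-})$. These configurations differ only if some particle jumps
at time $t$. By the Mecke formula, at each of the countably many jump times of a
particle, the other particles form a Poisson process. Its occupied components are
a.s.\ bounded, and adding one particle does not change this. Thus
$T\subset\mathcal E$ a.s.

The random measure $\mu_R(\dd t)=\alpha(R)^{-1}\1_{T_R}(t)\,\dd t$ has expected
mass one. By stationarity and \eqref{eq:energy}, its energy
$\iint|t-t'|^{-\gamma}\mu_R(\dd t)\mu_R(\dd t')$ has bounded expectation. The
energy dominates the squared mass. By the Paley--Zygmund and Markov inequalities,
there is $C'$ such that $\mu_R$ has mass at least $\frac12$ and energy at most
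$C'$ with probability bounded away from zero. With positive probability this
occurs for infinitely many integers $R$. A subsequential weak limit is then a
non-zero measure on $T$ with finite energy. So $T$ is non-empty and, by
Frostman's criterion, has dimension at least $\gamma$.

Finally, $\mathcal E$ is unchanged by spatial translations, under which the
Poisson process of trajectories is ergodic. The conclusion therefore holds almost
surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exc}]
For the Brownian Boolean model, \eqref{eq:main} and Proposition
\ref{prop:boolean} give
\[
\E[f_R(\eta_0)f_R(\eta_t)]\le\Phi_{f_R}(c\sqrt t)\le Ct^{-1+\beta}\alpha(R)^2,
\qquad 0<t\le1.
\]
So \eqref{eq:energy} holds for all $\gamma<\beta$, which proves (a).

For Voronoi percolation, \eqref{eq:main} and \eqref{eq:kappa} bound the same
correlation by $\Phi_{f_R}(ct)$. By \eqref{eq:V1}, condition \eqref{eq:energy}
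holds with $\gamma=0$. For Brownian particles it holds with $\gamma=\frac12$,
because
\[
\int_0^1t^{-1/2}\,\Phi_{f_R}(c\sqrt t)\,\dd t
=\frac2c\int_0^c\Phi_{f_R}(s)\,\dd s\le C\alpha(R)^2 .\qedhere
\]
\end{proof}

\begin{remark}[\textsc{exponents}]
The preprints \cite{OA}, which we do not use, announce that the expected number
of pivotal Voronoi tiles is of order $n^{3/4}$. With this input, the Brownian
threshold in Theorem \ref{thm:ns}(b) reads $n^{-3/2}$. We do not determine the
dimension of $\mathcal E$. A bound $\Phi_{f_R}(s)\le s^{-5/36+o(1)}\alpha(R)^2$,
as known on the triangular lattice \cite{GPS}, would give the lower bound $67/72$
for Brownian particles by the proof above. For the Boolean model, Proposition
\ref{prop:boolean} is too weak to produce exceptional times for the reservoir
dynamics itself. It suffices for Brownian motion because of the square root in
$\kappa(t)$.
\end{remark}

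\appendix
\section{The critical Boolean model in contact with reservoirs}\label{app}

We prove Proposition \ref{prop:boolean} by the exploration method of \cite{SS};
see \cite{LPY} for a general Poisson version and its application to crossings.

Let $\alpha(r,R)$ and $\alpha^*(r,R)$ be the probabilities of an occupied and of
a vacant path from $\Lambda_r$ to $\partial\Lambda_R$. Both are set to $1$ if
$r\ge R$. At criticality, the crossing probabilities of rectangles of a fixed
shape are bounded away from $0$ and $1$ at all scales larger than one \cite{ATT}.
This has the following standard consequences: for some $\beta\in(0,\frac12)$ and
all $1\le r\le R$,
\begin{equation}\label{eq:rsw}
\begin{gathered}
\alpha(r,R)\vee\alpha^*(r,R)\le C(r/R)^\beta,\\
\alpha(r)\,\alpha(r,R)\le C\alpha(R),\qquad
\alpha(r)\le C(R/r)^{1/2}\alpha(R).
\end{gathered}
\end{equation}
The first two come from circuits in annuli and the Harris inequality. For the
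third, a crossing of $\Lambda_{2R}$ gives two arms of length $R$, made of
distinct discs, from one of $O(R/r)$ squares of size $r$ on the vertical axis.
The BK inequality \cite{MR} then yields $\alpha(r,R)^2\ge cr/R$, which we insert
in the second bound.

Consider an algorithm which, using an independent random seed, successively
reveals $\eta$ in unit squares chosen from a fixed finite set. Its
\emph{revealment} $\delta$ is the largest probability that a given square is
revealed.

\begin{lemma}[\textsc{Schramm--Steif inequality}]\label{lem:SS}
If the algorithm outputs $F\in\{0,1\}$ and $g=\E[F\mid\eta]$, then
$\Phi_g(s)\le\E[F]^2+s^{-2}\,\delta\,\E[F]$.
\end{lemma}

\begin{proof}
Let $g=\sum_Sg_S$ be the Efron--Stein decomposition over sets of squares, and let
$h=\sum_{|S|=k}g_S$ with $k\ge1$. Let $\mathcal R$ be the set of revealed squares
and $\mathcal F$ the information held by the algorithm when it stops. Given
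$\mathcal F$, the other squares are independent with their original laws. The
terms $g_S$ of $h$ with $S\cap\mathcal R=\emptyset$ are then centred and mutually
orthogonal. They are also orthogonal to the remaining terms, each of which
depends on fewer than $k$ unrevealed squares. Thus
\[
\E[h^2\mid\mathcal F]\ge\E[h\mid\mathcal F]^2
+\sum_{|S|=k,\ S\cap\mathcal R=\emptyset}\E[g_S^2].
\]
Taking expectations gives $\E[\E[h\mid\mathcal F]^2]\le k\delta\,\E[h^2]$. Since
$\E[h^2]=\E[F\,\E[h\mid\mathcal F]]$, Cauchy--Schwarz yields
$\E[h^2]\le k\delta\,\E[F]$. The reservoir semigroup acts independently on the
squares and contracts centred functions of one square by $e^{-s}$. We conclude
with $\sum_kke^{-sk}\le s^{-2}$.
\end{proof}

To \emph{examine} a closed unit square means to reveal the $5\times5$ array of
squares centred at it. This determines $\cO$ in a neighbourhood of the square.

\begin{proof}[Proof of Proposition \ref{prop:boolean}]
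For $g_n$, choose a uniform vertical line through $\Lambda_n$ and examine the
squares of $\Lambda_n$ which meet it. Continue with every square joined to the
line by an occupied path in the examined part of $\Lambda_n$. This determines
$g_n$. By \eqref{eq:rsw}, the revealment is at most
$Cn^{-1}\sum_{k\le2n}k^{-\beta}\le Cn^{-\beta}$, and Lemma \ref{lem:SS} gives the
first bound. We prove the second bound in three steps.

\smallskip\noindent\emph{Step 1: exploring a rectangle.}
Let $Y$ be a fixed rectangle. Almost surely the circles are in general position,
and $\partial\cO\cap Y$ is a finite disjoint union of simple loops in the
interior and simple arcs with endpoints on $\partial Y$. The arcs divide $Y$ into
regions. Two occupied intervals of $\partial Y$ are connected in $\cO\cap Y$
exactly when they border the same region. Indeed, in that case the boundary of
the region connects them. Otherwise an arc, which is vacant on one side,
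separates them.

Examine the squares meeting $\partial Y$. Continue with every square joined to
$\partial Y$ by a path in the examined part of $\partial\cO\cap Y$. This finds
all the arcs, and so determines the connections between points of $\partial Y$.
Suppose that a revealed square has its centre $w$ at sup-distance at least
$k\ge6$ from $\partial Y$. Then an arc runs from $\Lambda_3(w)$ to
$\partial\Lambda_k(w)$. Along its two sides there are an occupied and a vacant
path from $\Lambda_4(w)$ to $\partial\Lambda_{k-1}(w)$. By the Harris inequality
and \eqref{eq:rsw}, this two-arm event has probability at most
\begin{equation}\label{eq:twoarm}
\alpha(4,k-1)\,\alpha^*(4,k-1)\le C\alpha(k)\,k^{-\beta}.
\end{equation}

\smallskip\noindent\emph{Step 2: exploring a random annulus.}
Fix integers $5\le a<b$. Let $\theta$ be uniform on $[1,2]$ and put
$\rho_j=\theta2^j$. Let $F$ be the indicator of an occupied path from
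$\Lambda_{\rho_a}$ to $\partial\Lambda_{\rho_b}$. For $j=b-1,\dots,a$, in this
order, stage $j$ applies Step 1 to four rectangles which tile the annulus between
$\partial\Lambda_{\rho_j}$ and $\partial\Lambda_{\rho_{j+1}}$. Their sides are
taken on the eight lines where a coordinate equals $\pm\rho_j$ or
$\pm\rho_{j+1}$. After stage $j$ we know whether $\Lambda_{\rho_j}$ is joined to
$\partial\Lambda_{\rho_b}$. If it is not, we stop. This algorithm computes $F$.

A square with centre $w$ can be revealed at stage $j$ only if
$2^j-4\le|w|_\infty\le2^{j+2}+4$, which leaves a bounded number of stages. Fix
such a $j$. Let $k$ be the distance from $w$ to the eight lines, truncated to
$[1,2^j]$. Then $\P(k\le u)\le Cu2^{-j}$ for $u\ge1$.

If $j+3<b$, stage $j$ takes place only when $\Lambda_{2^{j+3}}$ is joined to
$\partial\Lambda_{2^b}$. Given $\theta$, this event is independent of the two-arm
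event around $w$, since they depend on disjoint regions. By \eqref{eq:rsw},
$\alpha(2^{j+3},2^b)\le C\alpha(2^b)/\alpha(2^j)$, and this remains true when
$j+3\ge b$. We use \eqref{eq:twoarm}, or the trivial bound if $k<6$, and split
the values of $k$ dyadically. The square is then revealed at stage $j$ with
probability at most
\[
C\,\frac{\alpha(2^b)}{\alpha(2^j)}\sum_{i=0}^j2^{i-j}\alpha(2^i)\,2^{-\beta i}
\le C\alpha(2^b)\sum_{i=0}^j2^{(i-j)/2}\,2^{-\beta i}
\le C\alpha(2^b)\,2^{-\beta j}.
\]
Hence $\delta\le C\alpha(2^b)2^{-\beta a}$. Also
$\E[F]\le C\alpha(2^b)/\alpha(2^a)$. For $g=\E[F\mid\eta]$, Lemma \ref{lem:SS}
gives
\[
\Phi_g(s)\le C\,\frac{\alpha(2^b)^2}{\alpha(2^a)}
\Big(\frac1{\alpha(2^a)}+s^{-2}\,2^{-\beta a}\Big).
\]

\smallskip\noindent\emph{Step 3: conclusion.}
Given $R\ge3$, choose $b$ with $2^{b+1}\le R<2^{b+2}$. If $5\le a<b$, then
$f_R\le f_{2^{a-1}}\,g$. The two factors depend on disjoint regions, which evolve
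independently under the reservoir dynamics. By \eqref{eq:rsw},
\[
\Phi_{f_R}(s)\le\alpha(2^{a-1})\,\Phi_g(s)
\le C\alpha(R)^2\big(2^{a/2}+s^{-2}\,2^{-\beta a}\big).
\]
The last bound also holds for $a\ge b$, because then
$\Phi_{f_R}(s)\le\alpha(R)\le C2^{a/2}\alpha(R)^2$. Take $a\ge5$ with
$2^a\asymp s^{-2}$. Since $\beta<\frac12$, we obtain
$\Phi_{f_R}(s)\le Cs^{-2+2\beta}\alpha(R)^2$.
\end{proof}

\end{document}
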